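\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Cau}{\mathcal{C}}
\newcommand{\Gev}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pv}{\mathrm{p.v.}}
\newcommand{\rem}{\mathrm{rem}}
\newcommand{\md}{\mathrm{mod}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Inviscid damping with embedded eigenvalues]{Linear inviscid damping near monotone shear flows with embedded eigenvalues}
\author{Claude}
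\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long time behavior of the linearized Euler equations near any monotone shear flow of Gevrey class $2$ in a periodic channel, with no spectral assumption. Every sufficiently regular solution is a finite sum of modes plus a remainder which decays in $L^\infty$ at the Couette rates, and we find the optimal Sobolev regularity for this decay. The Gevrey order is optimal as well. Every larger Gevrey class contains a flow with infinitely many unstable modes, and a spectrally stable flow with a smooth solution of size $e^{a\sqrt t}$ along a sequence of times.
\end{abstract}

\maketitle

\section{Introduction}

The stability of shear flows in an ideal fluid has been studied since the work of Rayleigh \cite{Rayleigh} and Orr \cite{Orr}. Two mechanisms govern the linearized problem. Eigenvalues produce modes which grow or persist. The continuous spectrum mixes the vorticity and makes the velocity decay, an effect known as inviscid damping.

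For monotone flows in a channel, the spectrum was analyzed in \cite{RS,Faddeev,Stepin,Lin}. Sharp decay rates in $L^2$ were proved by Zillinger \cite{Zillinger} near the Couette flow, and by Wei, Zhang and Zhao \cite{WZZ} for general monotone flows; see also \cite{WZZhu}. Jia \cite{Jia} proved these rates in $L^\infty$ for $H^3$ data and identified the leading terms, and Lu \cite{Lu} extended the expansion to all orders. In all of these damping results, and in the nonlinear theorems \cite{IJ,MZ}, the hypotheses exclude embedded eigenvalues. We refer to \cite{BCJ} for recent work on non-monotone flows.

Less is known when embedded eigenvalues are present. Stepin \cite{Stepin} obtained an eigenfunction expansion and a time asymptotic formula for a class of profiles with finitely many eigenvalues. Ren and Zhang \cite{RZ} treated the flow $\tanh y$ on $\T\times\R$, which has a simple embedded eigenvalue. Li, Ren, Wang and Zhang \cite{LRWZ} considered monotone flows on $\T\times\R$ with a single embedded eigenvalue. If it is simple, they showed that the rest of the stream function is $O(t^{-1})$ in $L^2$, and deduced arbitrarily large amplification of the vorticity. If it is multiple, they constructed a linearly growing solution.

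Our first aim is to extend the main theorem of \cite{Jia} to flows with embedded eigenvalues of any finite order, under the optimal Sobolev assumption on the data. When there is no embedded eigenvalue, this lowers the regularity in \cite{Jia} from $H^3$ to $H^2$.

Our second aim is to remove the spectral hypothesis altogether. One would like to say that, for every smooth monotone flow, damping holds once finitely many modes are removed. We show that this is true for a given flow exactly when its embedded eigenvalues have finite order, and that this is automatic in the Gevrey class of order $2$.

Our third aim is to show that the statement is false in every larger Gevrey class, and to find the fastest growth that a spectrally stable monotone flow can produce.

\subsection{Equations and the main results}
Let $\T=\R/2\pi\mathbb Z$. The Euler equations in $\T\times[0,1]$, linearized at the flow $(b(y),0)$, read
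\begin{equation}\label{main}
\partial_t\omega+b(y)\partial_x\omega-b''(y)\partial_x\psi=0,\qquad \Delta\psi=\omega,\qquad \psi|_{y=0,1}=0 .
\end{equation}
Throughout, $b\in C^4([0,1])$ and $b'$ does not vanish. After a Galilean transformation, a rescaling of time and possibly a reflection in $x$, we may and do assume that
\begin{equation}\label{norm}
b'>0,\qquad b(0)=0,\qquad b(1)=1 .
\end{equation}
The initial data $\omega_0=\sum_{k\neq0}\omega_0^k(y)e^{ikx}$ are always real and have zero mean in $x$. It is thus enough to study the modes $k\geq1$. They satisfy $\partial_t\omega_k+ikL_k\omega_k=0$, where
\[
L_k=b+b''\,(k^2-\partial_y^2)^{-1}
\]
acts on $L^2(0,1)$ and the inverse is taken with Dirichlet conditions. We call $b$ \emph{spectrally stable} if no $L_k$ has a non-real eigenvalue.

For $\im c>0$ put $D_k(c):=Y(1)$, where $Y$ solves the Rayleigh equation
\begin{equation}\label{Rayleigh}
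Y''-k^2Y-\frac{b''}{b-c}\,Y=0
\end{equation}
with $Y(0)=0$ and $Y'(0)=1$. We check in Section \ref{sec:lap} that $D_k$ extends continuously to $\im c\ge0$, and that its zeros are the eigenvalues of $L_k$ in this half plane. The real zeros, which are the embedded eigenvalues, lie in $(0,1)$. If $b$ is smooth, then $D_k$ is smooth on $(0,1)$, and the \emph{order} of an embedded eigenvalue is its order as a zero of $D_k$. We use the following condition.

\smallskip
{\sl ({\bf A}) Either no $L_k$ has an embedded eigenvalue, or $b\in C^\infty([0,1])$ and all embedded eigenvalues have finite order.}
\smallskip

Under (A) there are only finitely many pairs $(k,c)$ such that $c$ is an eigenvalue of $L_k$. We denote by $m$ the largest order of an embedded eigenvalue, with $m=0$ if there is none, and set
\[
s_m:=\max\{2,\ m+3/2\}.
\]

\begin{theorem}\label{thm}
Assume (A). There is a bounded projection $\PP$ of finite rank, on the space of initial data in $H^{s_m}(\T\times[0,1])$, with the following properties. The solution of \eqref{main} with data $\PP\omega_0$ is a finite sum of terms
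\begin{equation}\label{modes}
\re\big(t^je^{ik(x-ct)}h(y)\big),
\end{equation}
where $k\ge1$, $c$ is an eigenvalue of $L_k$ with $\im c\geq0$, and $j<m$ if $c$ is real. Let $\omega,\psi$ be the solution with data $(I-\PP)\omega_0$, and set
\[
f(t,x,y):=\omega(t,x+b(y)t,y),\qquad \phi(t,x,y):=\psi(t,x+b(y)t,y).
\]

(1) There is a continuous function $F$ such that for $t\geq1$
\begin{equation}\label{Th1}
\|F\|_{L^\infty}+t\|f(t)-F\|_{L^\infty}+t\|\partial_y\psi(t)\|_{L^\infty}+t^2\sum_{j=0}^2\|\partial_x^j\psi(t)\|_{L^\infty}\lesssim\|\omega_0\|_{H^{s_m}} .
\end{equation}
In particular $\|\partial_y\phi(t)\|_{L^\infty}\lesssim t^{-1}\|\omega_0\|_{H^{s_m}}$.

(2) As $t\to\infty$, uniformly on $\T\times[0,1]$,
\begin{equation}\label{Th2}
\begin{split}
t^2\psi(t,x,y)&=\Psi(x-b(y)t,y)+\Psi_0(x,y)+\Psi_1(x-t,y)+o(1),\\
t\,\partial_y\psi(t,x,y)&=-b'(y)(\partial_x\Psi)(x-b(y)t,y)+o(1).
\end{split}
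\end{equation}
Here
\[
\Psi:=\frac{\partial_x^{-2}F}{b'(y)^2},\qquad \Psi_\sigma:=\sum_{k\ne0}\frac{\omega_0^k(\sigma)}{k^2b'(\sigma)^2}\,g_{k,\sigma}(y)e^{ikx}\quad(\sigma=0,1),
\]
and $g_{k,\sigma}\in H^1(0,1)$ solves \eqref{Rayleigh} with $c=\sigma$, $g_{k,\sigma}(\sigma)=1$ and $g_{k,\sigma}(1-\sigma)=0$.

(3) If $\omega_0|_{y=0,1}=0$, then $t^2\phi\to\Psi$ and $t\partial_y\phi\to0$ in $L^\infty$, and for $t\ge1$
\begin{equation}\label{Th3}
\|\nabla(f(t)-F)\|_{L^\infty}\lesssim t^{-1/2}\|\omega_0\|_{H^{s_m}} .
\end{equation}

(4) The exponent $s_m$ is optimal. If $s<s_m$, there is no constant $C$ such that $\|\psi(t)\|_{L^\infty}\le Ct^{-2}\|\omega_0\|_{H^s}$ for all $t\geq1$ and all $\omega_0\in H^{s_m}$.
\end{theorem}

\begin{remark}
For $m=0$, $\PP$ is the Riesz projection onto the unstable modes, so the theorem contains \cite[Theorem 1.1]{Jia}. Since $s_1=5/2$, the $H^3$ data used there also suffice when the embedded eigenvalues are simple. In all cases, the stream function with initial vorticity $\omega_0$ tends to zero if and only if $\PP\omega_0=0$.
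\end{remark}

For $d>1$, let $\Gev^d$ be the Gevrey class of smooth functions with $\|h^{(n)}\|_{L^\infty}\le C^{n+1}(n!)^d$ for some $C$ and all $n$. The next theorem shows that (A) is necessary for smooth flows, and that it always holds in $\Gev^2$.

\begin{theorem}\label{thm2}
Let $b\in C^\infty([0,1])$ satisfy \eqref{norm}.

(1) If $b\in\Gev^2$, or if $b''$ has no zero of infinite order, then (A) holds.

(2) If (A) fails, then for every $N$, every subspace of finite codimension in the space of smooth initial data contains some $\omega_0$ whose solution satisfies $\|\psi(t)\|_{L^2}\geq t^N$ for all large $t$.
\end{theorem}

Finally, the order $2$ cannot be increased.

\begin{theorem}\label{thm3}
(1) If $b\in C^4([0,1])$ is spectrally stable, then all solutions of \eqref{main} satisfy
\[
\|\omega(t)\|_{L^\infty}\le Ce^{C\sqrt t}\,\|\omega_0\|_{H^2},\qquad t\ge0 .
\]

(2) Let $d>2$. For each of the following properties there are flows $b\in\Gev^d$ satisfying \eqref{norm}, arbitrarily close in $C^1$ to $b(y)=y$, which have that property.
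\begin{itemize}
\item[(a)] The flow is spectrally stable, the only eigenvalue of the operators $L_k$ is the eigenvalue $1/2$ of $L_1$, and some solution with smooth data satisfies
\begin{equation}\label{growth}
\limsup_{t\to\infty}\,t^{-1/2}\log\|\psi(t)\|_{L^2}>0 .
\end{equation}
\item[(b)] $L_1$ has infinitely many eigenvalues with $\im c>0$.
\item[(c)] The flow is spectrally stable, and $L_1$ has infinitely many embedded eigenvalues.
\end{itemize}

(3) For every $d>1$ and every integer $m\geq1$ there is a spectrally stable flow $b\in\Gev^d$ with exactly one embedded eigenvalue, of order $m$.
\end{theorem}

\begin{remark}
The part of Theorem \ref{thm2} (1) on the zeros of $b''$ is elementary, and we claim no novelty for it; compare \cite{Faddeev,Stepin}. Flows with a multiple embedded eigenvalue appear in \cite{LRWZ}. When embedded eigenvalues are present, we have not tried to minimize the number of derivatives of $b$ used in Theorem \ref{thm}.
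\end{remark}

\subsection{Main idea of proof}
Fix $k\geq1$ and set
\[
v=b(y),\qquad \tau=kt,\qquad B(v)=b'(y),\qquad w=1/B,\qquad \Omega=w\,\omega_k .
\]
Then $B\in C^3([0,1])$ and $\int_0^1w\,dv=1$. We write $\psi$ for $\psi_k$ and $D$ for $D_k$. Let $A=-\partial_vB\partial_v+k^2w$, with Dirichlet conditions. The equations become
\begin{equation}\label{eqv}
\partial_\tau\Omega+iv\Omega=iB'\psi,\qquad \Omega=-A\psi .
\end{equation}
Thus $\Omega(\tau)=e^{-i\tau L}\Omega_0$, where $L=v+B'A^{-1}$ is similar to $L_k$. Integrating over a large circle, we have
\begin{equation}\label{contour}
\psi(\tau,v)=\frac1{2\pi i}\oint e^{-ic\tau}\Phi(v,c)\,dc,\qquad \Phi(\cdot,c):=A^{-1}(L-c)^{-1}\Omega_0 ,
\end{equation}
and $\Phi$ solves
\begin{equation}\label{Phi}
\Ray_c\Phi:=A\Phi+\frac{B'}{v-c}\Phi=\frac{\Omega_0}{v-c}.
\end{equation}

The jump of $\Phi$ across $[0,1]$ is a scalar function of $c$ times a classical singular eigenfunction $g(v,c)$; see \cite{Case,BM}. The operator $\Ray_c$ is coercive on each side of the critical layer $v=c$. After rescaling each side to a fixed interval, we can therefore estimate $g$ without any spectral information. Eigenvalues enter only through a scalar denominator. At an embedded eigenvalue the singular part of $g$ vanishes to the same order as this denominator, so the poles multiply only a smooth function, and their contribution can be computed.

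To pass to decay in time we use the vector field $X=\partial_v+i\tau$ of \cite{WZZhu}, and its counterpart $\Gamma=\partial_v+\partial_c$, used in \cite{WZZ,JiaG}. The regular solution in Lemma \ref{frob}, and the idea of expressing $D$ through it, come from \cite{WZZ}.

The role of $\Gev^2$ is modelled on the work of Pavlov \cite{Pavlov} on non-selfadjoint Schr\"odinger operators. He proved finiteness of the point spectrum by a uniqueness theorem for analytic functions with Gevrey boundary values, and showed sharpness by inverse spectral theory. Here we solve an inverse problem for the Rayleigh equation, in which $D_1$ is prescribed exactly. The resulting flows are concentrated perturbations of the Couette flow, of the kind used in \cite{LZ,SZ}.

Implicit constants may depend on $b$, but not on $k$, $v$, $c$, $\tau$ or the data. In arguments that concern only finitely many $k$, dependence on $k$ is harmless and is not tracked. We write $\|\cdot\|$ for the norm of $L^2(0,1)$, $\|h\|_{H^2_k}=\sum_{j\le2}k^{2-j}\|h^{(j)}\|$, and
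\[
\rho(c)=c(1-c),\qquad \nu=1+k\rho,\qquad \kappa=k\rho/\nu .
\]
On $[0,1]$ we have $|(1/\nu)^{(j)}|\lesssim k^j/\nu$ and $|\kappa^{(j)}|\lesssim k^j$ for $j\le2$.

\section{Bounds on the generalized eigenfunctions}

Let $J\subset[0,1]$ be an interval, and let $c\in\R$ lie outside the interior of $J$. For $u\in H_0^1(J)$,
\begin{equation}\label{coer}
\int_JB|u'|^2+\frac{B'}{v-c}|u|^2\,dv=\int_JB\Big|u'-\frac{u}{v-c}\Big|^2dv\geq\min B\int_J|u'|^2\,dv .
\end{equation}
The equality is an integration by parts. The inequality follows from the same equality with $B\equiv1$. Hence for each $c\in[0,1]$ there is a unique $g(\cdot,c)\in H^1(0,1)$ with
\[
\Ray_cg=0\ \text{ on }(0,c)\cup(c,1),\qquad g(c,c)=1,\qquad g(\sigma,c)=0\ \text{ for }\sigma\in\{0,1\}\setminus\{c\}.
\]

For $\sigma\in\{0,1\}$ put $\ell=\sigma-c$ and $\mu=1+k|\ell|$. For a function $h$ on $[0,1]$ write $\widetilde h(\theta,c)=h(c+\theta\ell)$, $\theta\in[0,1]$. The function $\gamma(\theta,c)=g(c+\theta\ell,c)$ solves
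\begin{equation}\label{gam}
\partial_\theta(\widetilde B\,\partial_\theta\gamma)=k^2\ell^2\widetilde w\gamma+\ell\,\widetilde{B'}\,\frac{\gamma}{\theta},\qquad\gamma(0,c)=1,\quad\gamma(1,c)=0 .
\end{equation}
We use this problem to define $\gamma$ also when $\ell=0$. Derivatives of $\gamma$ in $c$ are taken at fixed $\theta$.

\begin{lemma}\label{lemgam}
The map $c\mapsto\gamma(\cdot,c)\in H^1(0,1)$ is $C^2$ on $[0,1]$, and $C^\infty$ if $b$ is smooth. For $j\le2$,
\begin{equation}\label{g1}
\|\partial_\theta\partial_c^j\gamma\|+\mu\|\partial_c^j\gamma\|\lesssim k^j\mu^{1/2},\qquad|\partial_c^j\gamma|\lesssim k^j,\qquad|\partial_c^j(\gamma-1)|\lesssim k^{j+1/2}\theta^{1/2}.
\end{equation}
Moreover
\begin{equation}\label{g2}
|\gamma_\theta|\lesssim\mu+|\ell||\log\theta|,\qquad|\gamma_{\theta c}|\lesssim\mu(k+|\log\theta|),\qquad\theta|\gamma_{\theta\theta}|\lesssim k\mu|\ell| .
\end{equation}
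\end{lemma}

\begin{proof}
Let $\|u\|_\mu=\|u'\|+\mu\|u\|$, so that $\|u\|_{L^\infty}\lesssim\mu^{-1/2}\|u\|_\mu$. For real $u\in H^1$ and $e\in H^1_0$ set
\[
\mathfrak q_c(u,e)=\int_0^1\widetilde Bu'e'+k^2\ell^2\widetilde w\,ue+\ell\,\widetilde{B'}\,\frac{ue}{\theta}\,d\theta .
\]
By \eqref{coer} and Poincar\'e's inequality, $\mathfrak q_c(e,e)\gtrsim\|e\|_\mu^2$. The coefficients are $C^2$ in $c$, and Hardy's inequality gives $|\partial_c^j\mathfrak q_c(u,e)|\lesssim k^j\|u\|_\mu\|e\|_\mu$ for $j\le2$. The function $\max\{1-\mu\theta,0\}$ has the boundary values of $\gamma$ and norm $\lesssim\mu^{1/2}$. The Lax--Milgram lemma therefore gives $\|\gamma\|_\mu\lesssim\mu^{1/2}$, together with the stated regularity in $c$. For $j=1,2$ we have $\partial_c^j\gamma\in H^1_0$. Differentiating $\mathfrak q_c(\gamma,e)=0$ then gives $\|\partial_c^j\gamma\|_\mu\lesssim k^j\mu^{1/2}$. This implies all of \eqref{g1}.

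Let $Z=\widetilde B\gamma_\theta$. By \eqref{gam} and \eqref{g1},
\[
|\partial_\theta Z|\lesssim\mu^2+|\ell|/\theta,\qquad|\partial_\theta\partial_cZ|\lesssim k\mu^2+\mu/\theta,\qquad\|Z\|+k^{-1}\|\partial_cZ\|\lesssim\mu^{1/2}.
\]
Each $\theta\in(0,1]$ is an endpoint of an interval $J\subset[\theta/2,1]$ of length $1/(4\mu)$. Comparing $Z(\theta)$ and $\partial_cZ(\theta)$ with their averages over $J$ gives the first two bounds in \eqref{g2}. The third follows from \eqref{gam}.
\end{proof}

We call a function $\K(v,c)$ on $[0,1]^2$ \emph{admissible} if it is $C^2$ off the diagonal, if $\K$ and $\Gamma\K$ are continuous across the diagonal for $0<c<1$, and if
\begin{equation}\label{adm}
\begin{gathered}
|\K|\lesssim\frac\kappa k,\qquad|\Gamma\K|\lesssim1,\qquad|\partial_v\K|\lesssim1+\frac\kappa k\big|\log|v-c|\big|,\\
|\Gamma^2\K|+|\partial_v\Gamma\K|\lesssim k+\big|\log|v-c|\big| .
\end{gathered}
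\end{equation}

\begin{lemma}\label{lemK}
The function $\K=\rho g/\nu$ is admissible, uniformly in $k$. For $0<v<1$ and $\sigma\in\{0,1\}$ we have $\Gamma\K(v,\sigma)=(-1)^\sigma g(v,\sigma)$.
\end{lemma}

\begin{proof}
When $v$ lies between $c$ and $\sigma$, we have $\rho g=pU$ with $p=c+\sigma-1$ and $U=\ell\gamma$. In the variables $(\theta,c)$, $\partial_v=\ell^{-1}\partial_\theta$ and $\Gamma=\partial_c+\theta\ell^{-1}\partial_\theta$. Thus
\begin{gather*}
\partial_vU=\gamma_\theta,\qquad\Gamma U=-\gamma+\ell\gamma_c+\theta\gamma_\theta,\qquad\partial_v\Gamma U=\gamma_{\theta c}+\frac\theta\ell\gamma_{\theta\theta},\\
\Gamma^2U=-2\gamma_c+\ell\gamma_{cc}+2\theta\gamma_{\theta c}+\frac{\theta^2}{\ell}\gamma_{\theta\theta}.
\end{gather*}
Note that $|p|\mu\le\nu$ and $\theta\geq|v-c|$. With $\Lambda=\big|\log|v-c|\big|$, Lemma \ref{lemgam} gives
\begin{gather*}
|\rho g|\lesssim\rho,\qquad|\Gamma(\rho g)|\lesssim\nu,\qquad|\partial_v(\rho g)|\lesssim\nu+\rho\Lambda,\\
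|\Gamma^2(\rho g)|+|\partial_v\Gamma(\rho g)|\lesssim\nu(k+\Lambda).
\end{gather*}
Dividing by $\nu$ we obtain \eqref{adm}. The $C^2$ regularity off the diagonal follows from Lemma \ref{lemgam} and \eqref{gam}. As $\theta\to0$, $\Gamma(\rho g)=U+p\Gamma U$ tends to $\ell-p=1-2c$ for both values of $\sigma$, which gives the continuity. If $c\in\{0,1\}$ and $v\ne c$, then $p=0$ and $\nu=1$, so $\Gamma\K=\ell\gamma$. This is the last claim.
\end{proof}

Let $0<c<1$. The distribution $Ag+\pv\,B'g/(v-c)\in H^{-1}$ annihilates every $e\in H^1_0$ with $e(c)=0$. Therefore
\begin{equation}\label{lam}
\begin{gathered}
Ag+\pv\frac{B'g}{v-c}=\lambda(c)\delta_c,\\
\lambda(c):=\int_0^1B(\partial_vg)^2+k^2wg^2\,dv+\pv\int_0^1\frac{B'g^2}{v-c}\,dv .
\end{gathered}
\end{equation}

For smooth flows we also need the exact form of the singularity of $g$. The function $(v-c)\varphi$ solves $\Ray_cu=0$ if $\partial_v((v-c)^2B\partial_v\varphi)=k^2(v-c)^2w\varphi$. Integrating twice from $v=c$ and iterating, we find the solution
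\begin{equation}\label{series}
\varphi(v,c)=1+\sum_{n\geq1}k^{2n}(v-c)^{2n}\int_{1>\theta_1>\dots>\theta_{2n}>0}\ \prod_{j=1}^n\frac{\theta_{2j}^2}{\theta_{2j-1}^2}\prod_{i=1}^{2n}w\big(c+\theta_i(v-c)\big)\,d\theta .
\end{equation}
For $w\equiv1$ the integral equals $1/(2n+1)!$. Hence, if $b$ is smooth, then $\varphi\in C^\infty([0,1]^2)$, $\varphi\geq1$ and $\varphi=1+O((v-c)^2)$.

\begin{lemma}\label{frob}
Let $b\in C^\infty$ and $0<c<1$. For $v$ between $c$ and $\sigma$,
\begin{equation}\label{gexp}
g(v,c)=B(c)(v-c)\varphi(v,c)\int_v^\sigma\frac{w(z)\,dz}{(z-c)^2\varphi(z,c)^2}.
\end{equation}
In particular $g>0$ for $0<v<1$. Moreover $\lambda\in C^\infty(0,1)$, and there is a function $g_0\in C^\infty([0,1]\times(0,1))$ such that
\begin{equation}\label{gdec}
g=g_0+w(c)(v-c)\varphi(v,c)\Big[B'(c)\log|v-c|-\tfrac12\lambda(c)\sgn(v-c)\Big].
\end{equation}
\end{lemma}

\begin{proof}
By reduction of order, the right side of \eqref{gexp} solves the equation. Write
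\[
w(z)\varphi(z,c)^{-2}=w(c)+w'(c)(z-c)+(z-c)^2e(z,c)
\]
with $e$ smooth. The integral in \eqref{gexp} equals $I(\sigma,c)-I(v,c)$, where
\[
I(v,c)=-\frac{w(c)}{v-c}+w'(c)\log|v-c|+\int_c^ve(z,c)\,dz .
\]
So the right side of \eqref{gexp} is in $H^1$ and has the required boundary values, and it equals $g$. We have
\[
I(\sigma,c)=\tfrac12\big(I(1,c)+I(0,c)\big)+\tfrac12\big(I(1,c)-I(0,c)\big)\sgn(v-c).
\]
This gives \eqref{gdec} with the smooth function $\lambda_1=B(c)^2(I(0,c)-I(1,c))$ in place of $\lambda$. Insert this formula in \eqref{lam}. Only the term with $\sgn(v-c)$ produces a Dirac mass, and that mass is $\lambda_1\delta_c$. Hence $\lambda_1=\lambda$.
\end{proof}

\section{The limiting absorption principle}\label{sec:lap}

For $\im c\geq0$ we read $1/(v-c)$ as the distribution $\partial_v\log(v-c)$, where for real $c$ the logarithm is the limit from $\im c>0$. For $c\in(0,1)$ this is $\pv\,(v-c)^{-1}+i\pi\delta_c$. The map $c\mapsto\log(\cdot-c)\in L^2(0,1)$ is continuous on the closed half plane, and
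\begin{equation}\label{ibp}
\int_0^1\frac{h}{v-c}\,dv=-\int_0^1h'\log(v-c)\,dv\qquad\text{for }h\in H^1_0 .
\end{equation}
Hence $\Ray_c:H^1_0\to H^{-1}$ is a norm continuous family of compact perturbations of $A$. The lower half plane is treated by complex conjugation.

We use a quasi-derivative, as in \cite{SS}. Let
\[
V(v,c)=B'(v)\log(v-c)-\int_0^vB''(z)\log(z-c)\,dz,\qquad u^{[1]}=Bu'-Vu .
\]
Since $\partial_vV=B'/(v-c)$, the equation $\Ray_cu=0$ is equivalent to the system
\[
u'=w(u^{[1]}+Vu),\qquad(u^{[1]})'=k^2wu-wV(u^{[1]}+Vu).
\]
Its matrix has trace zero and depends continuously on $c$ in $L^1(0,1)$. Let $Y_0$ and $Y_1$ be the solutions with $Y_\sigma(\sigma)=0$ and $Y_\sigma^{[1]}(\sigma)=(-1)^\sigma$. As elements of $H^1$, they are continuous for $\im c\geq0$ and holomorphic for $\im c>0$. Their Wronskian is
\[
Y_1Y_0^{[1]}-Y_0Y_1^{[1]}=Y_0(1,c)=D(c).
\]
This extends $D$ continuously to $\im c\ge0$, and $\Ray_c$ is invertible exactly when $D(c)\neq0$. Since $\int_0^1w=1$, we have $D(c)\to\sinh k/k$ as $c\to\infty$.

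\begin{lemma}\label{lemD}
For $0<c<1$,
\begin{equation}\label{Dfac}
D(c)=Y_0(c,c)\,Y_1(c,c)\,\big(\lambda(c)+i\pi B'(c)\big),\qquad Y_\sigma(c,c)\neq0 .
\end{equation}
The zeros of $D$ are the eigenvalues of $L$ with $\im c\geq0$, and the real ones lie in $(0,1)$. There is $k_0$ such that $D$ has no zeros for $k\geq k_0$.
\end{lemma}

\begin{proof}
By \eqref{coer}, $Y_\sigma=Y_\sigma(c,c)g$ between $\sigma$ and $c$. In particular $Y_\sigma(c,c)\ne0$, and
\[
Y_0(\min\{v,c\},c)\,Y_1(\max\{v,c\},c)=Y_0(c,c)Y_1(c,c)\,g(v,c).
\]
The operator $\Ray_c$ maps the left side to $D(c)\delta_c$, and it maps $g$ to $(\lambda+i\pi B'(c))\delta_c$. This proves \eqref{Dfac}. By \eqref{coer} again, $D$ has no zero on $\R\setminus(0,1)$.

For non-real $c$, the correspondence between zeros and eigenvalues is clear from \eqref{Phi}. If $c\in(0,1)$ is a zero, then $\lambda(c)=B'(c)=0$, so $Ag=-B'g/(v-c)\in L^2$ is an eigenfunction. Conversely, let $L\Omega=c\Omega$ with $c$ real and $u=A^{-1}\Omega\neq0$. Then $B'u/(v-c)=-\Omega\in L^2$, so $B'(c)u(c)=0$ if $c\in[0,1]$. Thus $\Ray_cu=0$ and $D(c)=0$.

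Finally, for $u\in H^1_0$,
\[
\Big|\int_0^1\frac{B'|u|^2}{v-c}\,dv\Big|\lesssim k^{-1/2}\big(\|u'\|^2+k^2\|u\|^2\big).
\]
This follows from \eqref{ibp} if $|c|\le2$, and is immediate otherwise. So $\Ray_c$ is injective for large $k$.
\end{proof}

We denote the Cauchy integral by $\Cau h(z)=\frac1\pi\int_\R\frac{h(x)}{x-z}\,dx$.

\begin{lemma}\label{lemDs}
Let $b\in C^\infty$. Then $D=\sinh k/k+\Cau[\im D]$, where $\im D$ vanishes on $\R\setminus(0,1)$ and
\begin{equation}\label{ImD}
\im D(c)=-\pi\rho(c)\,w'(c)\,\varphi(0,c)\varphi(1,c),\qquad0<c<1 .
\end{equation}
The order $m_*$ of a real zero $c_*$ is the smaller of the orders of vanishing of $\lambda$ and $B'$ at $c_*$. If $m_*<\infty$, then
\begin{equation}\label{Dlow}
|D(c)|\gtrsim|c-c_*|^{m_*}\qquad\text{for $c$ near $c_*$ with }\im c\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{gexp} we get $B(0)\partial_vg(0,c)=B(c)/(c\,\varphi(0,c))$. Hence $Y_0(c,c)=c\,w(c)\varphi(0,c)$, and in the same way $Y_1(c,c)=(1-c)w(c)\varphi(1,c)$. These factors are smooth and positive, and $w'=-w^2B'$. So \eqref{Dfac} gives \eqref{ImD} and the claim on the order. The function $D$ is real on $\R\setminus(0,1)$, and the representation follows from Schwarz reflection and Cauchy's formula. It shows that $D$ is smooth up to the boundary near each point of $(0,1)$. Taylor's formula and the Cauchy--Riemann equations then give \eqref{Dlow}.
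\end{proof}

Under (A), the zeros of $D$ therefore form a compact discrete set, so there are finitely many.

For $\Omega_0\in H^1$, the solution of \eqref{Phi} is
\begin{equation}\label{green}
\Phi(v,c)=\frac1{D(c)}\int_0^1Y_0(\min\{v,z\},c)\,Y_1(\max\{v,z\},c)\,\frac{\Omega_0(z)}{z-c}\,dz .
\end{equation}
By \eqref{ibp}, $D\Phi$ is continuous on $[0,1]\times\{\im c\geq0\}$. For fixed $k$ and bounded $c$ it is $O(\|\Omega_0\|_{H^1})$. Thus, away from the zeros of $D$, $\Phi$ has continuous boundary values $\Phi^\pm$ from $\pm\im c>0$. They agree on $\R\setminus(0,1)$.

\begin{lemma}\label{lemjump}
Let $0<c<1$ and $D(c)\neq0$. Then $\Phi^\pm=\Phi^0+a_\pm g$, where $\Phi^0$ does not depend on the sign, $|\Phi^0|\lesssim\|\Omega_0\|$, and
\begin{equation}\label{apm}
a_\pm(c)=\Phi^\pm(c,c)=\frac{n(c)\pm i\pi\Omega_0(c)}{\lambda(c)\pm i\pi B'(c)},\qquad n(c):=\pv\int_0^1\frac{\Omega_0(v)g(v,c)}{v-c}\,dv .
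\end{equation}
Consequently
\begin{equation}\label{adef}
\Phi^+-\Phi^-=2\pi i\,a\,g,\qquad a:=\frac{\lambda\Omega_0-B'n}{\lambda^2+\pi^2B'^2}.
\end{equation}
\end{lemma}

\begin{proof}
On each of the intervals $J=(0,c)$ and $J=(c,1)$, the function $\Phi^\pm-\Phi^\pm(c,c)g$ is in $H^1_0(J)$ and solves \eqref{Phi}. By \eqref{coer} and Hardy's inequality this solution is unique and satisfies the stated bound. Testing \eqref{Phi} with $g$ and using \eqref{lam} gives \eqref{apm}.
\end{proof}

\section{Regularity of the spectral measure}

In this section and in Lemma \ref{mode} we fix $k\ge1$, and assume that either $D$ has no real zero, or $b$ is smooth and the real zeros have order at most $m<\infty$. We set $N_k=\|\Omega_0\|_{H^2_k}$ in the first case and $N_k=\|\Omega_0\|_{H^{s_m}}$ in the second, which occurs only for $k<k_0$. For each real zero $c_*$ we choose $\chi_*\in C_c^\infty(0,1)$ equal to $1$ near $c_*$, with disjoint supports. Let $\chi$ be the sum of these functions.

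The amplitude $a$ has logarithmic singularities at the endpoints. We measure it with the norm
\[
\|h\|_\W:=k^2\|h\|+k\|h'\|+\|\kappa h''\| .
\]
The inequality $\|u\|_{L^\infty}^2\lesssim\|u\|^2+\|u\|\|u'\|$ gives
\begin{equation}\label{Wemb}
\|h\|_{L^\infty}\lesssim k^{-3/2}\|h\|_\W,\qquad\|\kappa h'\|_{L^\infty}\lesssim k^{-1/2}\|h\|_\W .
\end{equation}
Also $\kappa h'\in H^1$ vanishes at both endpoints, because $h'\in L^2$.

\begin{lemma}\label{lema}
The function $\alpha:=(1-\chi)\nu a/\rho$ satisfies $\|\alpha\|_\W\lesssim\|\Omega_0\|_{H^2_k}$, and $\alpha(\sigma)=w(\sigma)\Omega_0(\sigma)$ for $\sigma\in\{0,1\}$.
\end{lemma}

\begin{proof}
Call $M$ a \emph{multiplier} if, for some $\eta$ with $\|\eta\|\lesssim1$,
\[
|M|\lesssim1,\qquad|\kappa M'|\lesssim k,\qquad|M'|+k^{-1}|\kappa M''|\lesssim k+\eta .
\]
By Leibniz's rule and \eqref{Wemb}, multipliers act boundedly on $\W$. Products of multipliers are multipliers, and so is $1/M$ if $|M|\gtrsim1$. Any function with $|M^{(j)}|\lesssim k^j$ for $j\le2$ is a multiplier.

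Let $\Hil h(c)=\pv\int_0^1h(v)(v-c)^{-1}dv$. This operator is bounded on $L^2$, and
\begin{equation}\label{Hder}
(\Hil h)'=\Hil(h')-\frac{h(0)}c-\frac{h(1)}{1-c}.
\end{equation}

{\bf Step 1: the denominator.} Let $M=\rho(\lambda+i\pi B')/\nu$. Changing variables in \eqref{lam}, we find
\[
M=\frac{(1-c)E_0+cE_1}{\nu}+\frac\kappa k(R+i\pi B')+\frac{\rho\,\Hil B'}{\nu},
\]
where, with $\gamma$ and $\ell$ depending on $\sigma$,
\[
E_\sigma=\int_0^1\widetilde B\gamma_\theta^2+k^2\ell^2\widetilde w\gamma^2\,d\theta,\qquad R=\sum_{\sigma=0,1}(2\sigma-1)\int_0^1\widetilde{B'}\,\frac{\gamma^2-1}{\theta}\,d\theta .
\]
By \eqref{g1}, $|E_\sigma^{(j)}|\lesssim k^j\mu$ and $|R^{(j)}|\lesssim k^{j+1/2}$ for $j\le2$. We also have $1=\gamma(0,c)^2\lesssim\mu^{-1}\|\gamma\|_\mu^2\lesssim\mu^{-1}E_\sigma$. So the first two terms of $M$ are multipliers, the first is $\gtrsim1$, and the second is $O(k^{-1/2})$. By \eqref{Hder},
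\begin{gather*}
|\rho\Hil B'|\lesssim\rho^{1/2},\qquad|(\rho\Hil B')'|\lesssim1+|\log\rho|,\\
\rho|(\rho\Hil B')''|\lesssim1+|\Hil B'''| .
\end{gather*}
Hence the third term is a multiplier, and it is $O(k^{-1/2})$. After enlarging $k_0$, we conclude that $|M|\gtrsim1$ for $k\geq k_0$.

For every $k$, $M$ is continuous on $[0,1]$ and $M(\sigma)=E_\sigma(\sigma)=B(\sigma)$, since $\gamma=1-\theta$ when $\ell=0$. By \eqref{Dfac}, $M$ vanishes only at the real zeros of $D$. Thus $(1-\chi)/|M|^2$ is a multiplier in all cases.

{\bf Step 2: the numerator.} We have
\begin{equation}\label{n1}
n=\Hil\Omega_0+n_1,\qquad n_1=\sum_{\sigma=0,1}(2\sigma-1)\int_0^1\widetilde{\Omega}_0\,\frac{\gamma-1}{\theta}\,d\theta .
\end{equation}
Note that $\|\partial_c^j\widetilde\Omega_0(\theta,\cdot)\|\le(1-\theta)^{-1/2}\|\Omega_0^{(j)}\|$. Minkowski's inequality and \eqref{g1} then give $\|n_1\|_{H^2_k}\lesssim k^{1/2}\|\Omega_0\|_{H^2_k}$. Using \eqref{Hder} and $\kappa\le k\rho$, we obtain
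\begin{align*}
\|\kappa\Hil\Omega_0\|_\W&\lesssim k^2\|\Hil\Omega_0\|+k\|\kappa(\Hil\Omega_0)'\|+\|\kappa^2(\Hil\Omega_0)''\|\\
&\lesssim\|\Omega_0\|_{H^2_k}+k^2\|\Omega_0\|_{L^\infty}+k\|\Omega_0'\|_{L^\infty}\lesssim k^{1/2}\|\Omega_0\|_{H^2_k}.
\end{align*}
So $\|\kappa n\|_\W\lesssim k^{1/2}\|\Omega_0\|_{H^2_k}$. The lemma now follows from the identity
\[
\alpha=\frac{1-\chi}{|M|^2}\Big[(\re M)\,\Omega_0-\frac{B'}{k}\kappa n\Big],
\]
since $\kappa n$ vanishes at the endpoints.
\end{proof}

We turn to a real zero $c_*$, of order $m_*\le m$. Put
\[
Q_\pm(v,c)=\chi_*(c)(c-c_*)^{m_*}a_\pm(c)\,g_0(v,c).
\]

\begin{lemma}\label{lememb}
(1) The maps $v\mapsto Q_\pm(v,\cdot)\in H^{m+3/2}(\R)$ are smooth, and each of their derivatives has norm $\lesssim N_k$. The function $\chi_*a\,(g-g_0)$ is a sum of two products $\alpha\K$, with $\K$ admissible, $\alpha$ compactly supported in $(0,1)$, and $\|\alpha\|_\W\lesssim N_k$.

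(2) Let $P_j^\pm(v)$, $1\le j\le m_*$, be the coefficient of $(c-c_*)^{m_*-j}$ in the Taylor expansion of $Q_\pm$ at $c_*$. Then, uniformly in $v$,
\begin{equation}\label{polar}
\Phi(v,c)=\sum_{j=1}^{m_*}\frac{P_j^\pm(v)}{(c-c_*)^j}+O(1)\qquad\text{as }c\to c_*,\quad\pm\im c>0 .
\end{equation}
For each $v$, the boundary values of $\Phi$, as distributions in $c$, satisfy
\begin{equation}\label{bv}
\chi_*\Phi(v,c\pm i0)=\frac{Q_\pm}{(c-c_*\pm i0)^{m_*}}+\chi_*\Phi^0+\chi_*a_\pm(g-g_0).
\end{equation}
\end{lemma}

\begin{proof}
Since $\gamma$ is smooth in $c$, the argument after \eqref{n1} shows that $\Omega_0\mapsto n_1$ is bounded on $H^j(0,1)$ for every integer $j\ge0$. By interpolation it is bounded on $H^{m+3/2}$. The operator $\Hil$ maps $H^{m+3/2}(0,1)$ to $H^{m+3/2}_{\rm loc}(0,1)$. Hence $\|\chi_*(n\pm i\pi\Omega_0)\|_{H^{m+3/2}}\lesssim N_k$. By Lemma \ref{lemDs}, the quotients
\[
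\frac{(c-c_*)^{m_*}}{\lambda\pm i\pi B'},\qquad\frac{B'}{\lambda\pm i\pi B'},\qquad\frac{\lambda}{\lambda\pm i\pi B'}
\]
are smooth near the support of $\chi_*$. This gives the claim on $Q_\pm$, and shows that $\chi_*B'a_\pm$ and $\chi_*\lambda a_\pm$ are bounded in $H^2$ by $CN_k$. Since $\Gamma(v-c)=0$, the functions $(v-c)\varphi\log|v-c|$ and $|v-c|\varphi$ are admissible after multiplication by a cutoff in $c\in(0,1)$. Part (1) now follows from \eqref{gdec}.

For real $c\neq c_*$, \eqref{bv} holds pointwise by Lemma \ref{lemjump}, and its last two terms are bounded. We have $Q_\pm(v,\cdot)\in C^{m_*}$, so $\Phi-\sum_jP_j^\pm(c-c_*)^{-j}$ is bounded on the real axis near $c_*$. By \eqref{Dlow} and \eqref{green}, this difference is $O(|c-c_*|^{-m_*})$ in a half disc centered at $c_*$. By the Phragm\'en--Lindel\"of principle it is bounded in the half disc. This proves \eqref{polar}, and \eqref{bv} follows.
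\end{proof}

\section{Proof of the main theorem}

The next lemma is proved in the appendix.

\begin{lemma}\label{osc}
Let $\K$ be admissible, let $\|\alpha\|_\W\le1$, and put $u(\tau,v)=\int_0^1e^{-ic\tau}\alpha(c)\K(v,c)\,dc$. Then for $0<v<1$
\[
i\tau Xu=\sum_{\sigma=0,1}(-1)^\sigma e^{-i\sigma\tau}\alpha(\sigma)\,\Gamma\K(v,\sigma)+u_1(\tau,v).
\]
Each of the functions $k^2u$, $k\tau u$, $k\partial_vu$, $\partial_vXu$ and $u_1$ has norm $\lesssim k^{-1}$ in $L^2_\tau\cap L^\infty_\tau$, uniformly in $v$. Each tends to zero uniformly in $v$ as $\tau\to\infty$.
\end{lemma}

We can now describe a single Fourier mode.

\begin{lemma}\label{mode}
The solution of \eqref{eqv} is the sum of two solutions, $\psi=\psi^\md+\psi^\rem$. The first is a finite sum of terms $\tau^je^{-ic_*\tau}P(v)$, where $D(c_*)=0$, and $j<m$ if $c_*$ is real. It depends linearly and boundedly on $\Omega_0$, lies in a fixed finite dimensional space, and vanishes for $k\geq k_0$.

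Let $f_k=-e^{iv\tau}BA\psi^\rem$. There is a continuous function $F_k$ such that for $\tau>0$
\begin{equation}\label{m1}
k^{1/2}|f_k|+\tau|f_k-F_k|+\tau^2|\psi^\rem|+\tau|\partial_v\psi^\rem|+\tau|X\psi^\rem|\lesssim k^{-1}N_k .
\end{equation}
As $\tau\to\infty$, uniformly in $v$,
\begin{equation}\label{m2}
\begin{split}
i\tau\partial_v\psi^\rem&=-w^2e^{-iv\tau}F_k+o(1),\\
-i\tau X\psi^\rem&=\sum_{\sigma=0,1}e^{-i\sigma\tau}w(\sigma)\Omega_0(\sigma)g(v,\sigma)+o(1),
\end{split}
\end{equation}
and $\tau^2\psi^\rem$ is the sum of the two left sides. If $\Omega_0(0)=\Omega_0(1)=0$, then for $\tau\geq1$
\begin{equation}\label{m3}
|\partial_v(f_k-F_k)|\lesssim\tau^{-1/2}k^{-1}N_k .
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1: the decomposition.} We collapse the contour in \eqref{contour} onto the real axis. This gives the residues of $e^{-ic\tau}\Phi$ at the non-real eigenvalues, plus
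\begin{equation}\label{realpart}
-\frac1{2\pi i}\int_\R e^{-ic\tau}\big[\Phi(v,c+i0)-\Phi(v,c-i0)\big]\,dc .
\end{equation}
We split the integral with $1-\chi$ and the $\chi_*$, and use \eqref{adef} and \eqref{bv}. The terms which do not involve $Q_\pm$ add up to
\begin{equation}\label{udef}
u(\tau,v):=-\int_0^1e^{-ic\tau}\Big[(1-\chi)ag+\sum_{c_*}\chi_*a\,(g-g_0)\Big]dc .
\end{equation}
By Lemmas \ref{lemK}, \ref{lema} and \ref{lememb}, $u$ is a finite sum of functions covered by Lemma \ref{osc}, with $\|\alpha\|_\W\lesssim N_k$.

For the remaining terms write $Q_\pm(v,c)=\int_\R e^{i(c-c_*)\xi}q_\pm(v,\xi)\,d\xi$, and recall that
\[
-\frac1{2\pi i}\int_\R\frac{e^{-ix\tau}}{(x\pm i0)^{m_*}}\,dx=\pm\frac{(-i\tau)^{m_*-1}}{(m_*-1)!}\,\mathbf 1_{\pm\tau>0}.
\]
It follows that $Q_+$ and $Q_-$ together contribute to \eqref{realpart} the quantity
\[
e^{-ic_*\tau}\int_\R\frac{(i(\xi-\tau))^{m_*-1}}{(m_*-1)!}\,q_+\,d\xi+e^{-ic_*\tau}r_*(\tau,v),
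\]
where
\[
r_*(\tau,v):=\int_\tau^\infty\frac{(i(\xi-\tau))^{m_*-1}}{(m_*-1)!}\,(q_--q_+)\,d\xi .
\]
The first term equals
\begin{equation}\label{res}
e^{-ic_*\tau}\sum_{j=1}^{m_*}\frac{(-i\tau)^{j-1}}{(j-1)!}\,P_j^+(v).
\end{equation}
By Lemma \ref{lememb}, $\langle\xi\rangle^{m+3/2}\partial_v^jq_\pm\in L^2_\xi$, continuously in $v$. The Cauchy--Schwarz inequality gives, for $j\le2$, $\tau\geq0$ and $T\geq1$,
\begin{equation}\label{rbound}
|\partial_v^jr_*|\lesssim\langle\tau\rangle^{-2}N_k,\qquad\sup_v|\partial_v^jr_*|=o(\tau^{-2}),\qquad\int_T^\infty\tau|\partial_\tau r_*|\,d\tau\lesssim T^{-1}N_k .
\end{equation}
For the last bound, use $\partial_\tau r_*=q_+-q_-$ if $m_*=1$, and $|\partial_\tau r_*|\lesssim\tau^{-3}N_k$ if $m_*\geq2$.

Let $\psi^\md$ be the sum of the terms \eqref{res} and of the residues with $\im c>0$. The functions $P_j^+$ are smooth, and they vanish at $v=0,1$ by \eqref{polar}. Insert \eqref{polar} in $(v-c)A\Phi+B'\Phi=\Omega_0$ and compare the negative powers of $c-c_*$. This gives $(L-c_*)AP_j^+=AP_{j+1}^+$, with $P^+_{m_*+1}=0$. So \eqref{res} is the stream function of the solution with data $-AP_1^+$. The $P_j^+$ are linear combinations of the fixed functions $\partial_c^ig_0(\cdot,c_*)$, $i<m_*$, with coefficients $O(N_k)$. The residues at non-real eigenvalues are given by Riesz projections of finite rank. They are also solutions, and their vorticities are as regular as $B'$. This proves the claims on $\psi^\md$.

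We are left with $\psi^\rem=u+z$, where $z$ is the sum of the terms $e^{-ic_*\tau}r_*$ and of the exponentially decaying residues with $\im c<0$. The function $z$ satisfies the first two bounds in \eqref{rbound}, and $z=0$ for $k\geq k_0$.

{\bf Step 2: proof of \eqref{m1} and \eqref{m2}.} By Lemma \ref{osc} and \eqref{rbound}, the functions $k^2\psi^\rem$, $\partial_v\psi^\rem$ and $\partial_vX\psi^\rem$ are $O(k^{-1}N_k)$, and they tend to zero uniformly. In the same way $|\tau X\psi^\rem|\lesssim k^{-1}N_k$. The second line of \eqref{m2} follows, with the endpoint values given by Lemmas \ref{lemK} and \ref{lema}.

The bounds on $u$ in $L^\infty_\tau$ and on $\tau u$ in $L^2_\tau$ give $\int_0^\infty|\psi^\rem|\,d\tau\lesssim k^{-2}N_k$. By \eqref{eqv},
\begin{equation}\label{dtf}
\partial_\tau f_k=iBB'e^{iv\tau}\psi^\rem .
\end{equation}
Since $|f_k(0)|\lesssim k^{-3/2}N_k$, we get $|f_k|\lesssim k^{-3/2}N_k$ for all $\tau\ge0$. Now we use the identities
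\begin{gather*}
\partial_v^2\psi^\rem=w^2e^{-iv\tau}f_k+k^2w^2\psi^\rem-wB'\partial_v\psi^\rem,\\
i\tau\partial_v\psi^\rem=\partial_vX\psi^\rem-\partial_v^2\psi^\rem,\qquad\tau^2\psi^\rem=i\tau\partial_v\psi^\rem-i\tau X\psi^\rem .
\end{gather*}
They give the bounds on $\psi^\rem$ and $\partial_v\psi^\rem$ in \eqref{m1}. By \eqref{dtf}, $f_k$ then converges to a limit $F_k$ at the stated rate. The same identities now give the first line of \eqref{m2}.

{\bf Step 3: proof of \eqref{m3}.} By \eqref{dtf}, for $T'>T\geq1$,
\[
\partial_v\big(f_k(T')-f_k(T)\big)=i(BB')'\int_T^{T'}e^{iv\tau}\psi^\rem\,d\tau+iBB'\int_T^{T'}e^{iv\tau}X\psi^\rem\,d\tau .
\]
The first term is $O(T^{-1}k^{-1}N_k)$. If $\Omega_0$ vanishes at the endpoints, Lemma \ref{osc} gives $\|\tau Xu\|_{L^2_\tau}\lesssim k^{-1}N_k$, and hence $\int_T^\infty|Xu|\,d\tau\lesssim T^{-1/2}k^{-1}N_k$. All parts of $Xz$ are $O(\tau^{-2}N_k)$, except for the terms $i\tau e^{-ic_*\tau}r_*$. For these we use $|B'(v)|\lesssim|v-c_*|$ and integrate by parts in $\tau$. By \eqref{rbound},
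\[
\Big|B'(v)\int_T^{T'}e^{i(v-c_*)\tau}\tau r_*\,d\tau\Big|\lesssim\sup_{\tau\geq T}\tau|r_*|+\int_T^\infty\big(|r_*|+\tau|\partial_\tau r_*|\big)\,d\tau\lesssim T^{-1}N_k .
\]
Letting $T'\to\infty$ proves \eqref{m3}.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}
We define $\PP\omega_0$ to be the real function whose $k$-th mode, for $k\geq1$, is $-BA\psi^\md(0)$. By Lemma \ref{mode}, $\PP$ is bounded and has finite rank, and it produces solutions of the form \eqref{modes}.

We have $\sum_kN_k^2\lesssim\|\omega_0\|_{H^{s_m}}^2$. Let $F$ be the real function with Fourier coefficients $F_k$. With $\tau=kt$, the bounds \eqref{m1} and \eqref{m3} show that the $k$-th mode of each term in \eqref{Th1} is $O(k^{-1}N_k)$. When $\omega_0$ vanishes on the boundary, they show the same for $t^{1/2}\nabla(f-F)$. The Cauchy--Schwarz inequality now gives \eqref{Th1} and \eqref{Th3}.

The expansions \eqref{Th2} follow from \eqref{m2} by dominated convergence in $k$, since $w(\sigma)\Omega_0(\sigma)=\omega_0^k(\sigma)/b'(\sigma)^2$ and $g(b(y),\sigma)=g_{k,\sigma}(y)$. The limits in (3) follow in the same way, because the $k$-th mode of $\partial_y\phi$ is $Be^{iv\tau}X\psi^\rem$.

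A nonzero finite sum of terms \eqref{modes} has a stream function which does not tend to zero. The solution with data $(I-\PP)\PP\omega_0$ is such a sum, and its stream function tends to zero by (1). Hence $\PP^2=\PP$.

It remains to prove (4). First let $0\le s<2$. Fix $k\geq k_0$, and take $\Omega_0=e^{i\xi v}\zeta(v)$ with $\zeta\in C_c^\infty(0,1)$ and $\xi\to+\infty$. By \eqref{n1} and the Riemann--Lebesgue lemma, $e^{-i\xi c}n(c)\to i\pi\zeta(c)$ pointwise and boundedly. Therefore, by \eqref{adef} and \eqref{udef},
\[
\psi(\xi,v)=-\int_0^1e^{-ic\xi}a\,g\,dc\ \longrightarrow\ -\int_0^1\frac{\zeta(c)g(v,c)}{\lambda+i\pi B'}\,dc .
\]
The limit is nonzero for suitable $\zeta$ and $v$, while $\xi^{-2}\|\Omega_0\|_{H^s}\to0$. So the estimate fails.

Now let $m\geq1$ and $2\le s<m+3/2$, and suppose that the estimate holds. Choose $\beta\in(0,1)$ with $s<m+\beta+1/2$, and a mode $k$ with an embedded eigenvalue $c_*$ of order $m$. Let $\Omega_0$ be real and smooth, with $\|\Omega_0\|_{H^s}\lesssim1$. The estimate at $t=1$ bounds $\psi^\md$ at that time. By finite dimensionality, all the coefficients of $\psi^\md$ are then bounded in every $C^j$ norm. Thus $|\psi^\rem|\lesssim\langle\tau\rangle^{-2}$ for $\tau\ge0$. By \eqref{dtf}, $\partial_v^2\psi^\rem$ is bounded, and interpolation gives $|\partial_v\psi^\rem|\lesssim\langle\tau\rangle^{-1}$. It follows that the Laplace transform
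\[
-i\int_0^\infty e^{ic\tau}\psi^\rem(\tau,v)\,d\tau
\]
is bounded in $C^\beta([0,1]\times\R)$. This transform equals $\Phi^+$ minus the polar parts of $\Phi$ at the zeros of $D$. We set $v=c$, multiply by $\lambda+i\pi B'$, and use \eqref{apm}. Near $c_*$ we get
\[
n(c)+i\pi\Omega_0(c)=p(c)+O(|c-c_*|^{m+\beta}),
\]
where $p$ is a polynomial of degree at most $m$ and the constant does not depend on $\Omega_0$. Take $\Omega_0=\delta^{s-1/2}\zeta((v-c_*)/\delta)$, with $\zeta\in C_c^\infty(1,3)$ real and $\zeta(2)=1$. Since $n$ is real and $\Omega_0$ vanishes near $c_*$, we have $\im p=0$. At $c=c_*+2\delta$ we then obtain $\delta^{s-1/2}\lesssim\delta^{m+\beta}$, which is false for small $\delta$. \qed

\section{The Gevrey threshold}

For $d>1$ and $r>0$ we use the norm
\[
\|h\|_{d,r}=\sum_{n\geq0}\frac{r^n}{(n!)^d}\|h^{(n)}\|_{L^\infty(0,1)} .
\]
It is submultiplicative, and $h\in\Gev^d$ if and only if it is finite for some $r$. Gevrey classes are stable under composition, reciprocals and inverse functions, so $b\in\Gev^d$ if and only if $w\in\Gev^d$. Composition with the maps $c\mapsto c+\theta(\sigma-c)$, $0\le\theta\le1$, does not increase the norm. Hence \eqref{series} gives
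\begin{equation}\label{phigev}
\|\varphi(\sigma,\cdot)-1\|_{d,r}\le\frac{\sinh Z}{Z}-1,\qquad Z=k(1+r)\|w\|_{d,r}.
\end{equation}

We also note that the boundary value of $\Cau h$, for $h\in L^p(\R)$ with $1<p<\infty$, is locally in $\Gev^d$ on any open set where $h$ is. To see this, localize $h$ with a $\Gev^d$ cutoff and use that the Hilbert transform is bounded on $H^1(\R)$ and commutes with derivatives. The rest of $h$ contributes an analytic function.

\subsection{Proof of Theorem \ref{thm2}}
(1) If $b''$ has no zero of infinite order, the claim follows from Lemma \ref{lemDs}. Let $b\in\Gev^2$. By \eqref{phigev} and Lemma \ref{lemDs}, $D$ is locally in $\Gev^2$ on $(0,1)$. Suppose that it vanishes to infinite order at $c_*$. Taylor's formula gives $|D(x)|\le C^{n+1}n!\,|x-c_*|^n$ for all $n$ and all real $x$ near $c_*$. Optimizing in $n$, we get $|D(x)|\le Ce^{-\delta/|x-c_*|}$ for some $\delta>0$. Hence
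\[
\int_\R\frac{\log|D(x)|}{1+x^2}\,dx=-\infty .
\]
This is impossible for a bounded holomorphic function in the upper half plane which is not identically zero \cite[Chapter II]{Garnett}.

(2) Let $c_*$ have infinite order for some $k$, and put $P_j=\partial_c^jg_0(\cdot,c_*)/j!\in C^\infty([0,1])$. Both $\lambda$ and $B'$ vanish to infinite order at $c_*$. By \eqref{gdec}, $P_j(v)=\partial_c^jg(v,c_*)/j!$ for $v\neq c_*$. In particular $P_j(0)=P_j(1)=0$. Differentiating $(v-c)Ag+B'g=0$ in $c$, we obtain
\[
(L-c_*)AP_0=0,\qquad(L-c_*)AP_j=AP_{j-1}\quad(j\geq1).
\]
Since $P_0\neq0$, this is an infinite Jordan chain, and the $P_j$ are linearly independent. The real span of the functions $\re(e^{ikx}BAP_j)$, $j>N$, therefore meets every subspace of finite codimension in a nonzero element. If $j$ is the largest index which occurs in this element, then $\|\psi(t)\|_{L^2}\approx t^j$ for large $t$. \qed

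\subsection{An inverse problem}
Let $\mathcal T_d$ be the set of functions $\Theta$ which are holomorphic for $\im z>0$, continuous for $\im z\geq0$, and tend to $1$ at infinity, and whose restriction to $\R$ is locally in $\Gev^d$ and real for $|x|\geq1$. Such a function satisfies $\Theta=1+\Cau[\im\Theta]$. The set $\mathcal T_d$ is closed under products and under $\Theta\mapsto\Theta(\cdot/\delta)$ for $0<\delta\le1$.

\begin{lemma}\label{inv}
Let $d>1$ and $\Theta\in\mathcal T_d$. For all small $\varepsilon>0$ there is $b\in\Gev^d$ satisfying \eqref{norm}, with $\|b-y\|_{C^1}\lesssim\varepsilon$ and
\begin{equation}\label{presc}
D_1(c)=\sinh(1)\,\Theta\Big(\frac{c-1/2}{\varepsilon}\Big).
\end{equation}
If $\re\Theta\geq-1/10$ on the closed half plane, then in addition $L_k$ has no eigenvalues for $k\geq2$. In this lemma and its proof, constants depend on $\Theta$ but not on $\varepsilon$.
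\end{lemma}

\begin{proof}
{\bf Step 1: construction of the flow.} Let $\Theta_\varepsilon(c)=\Theta((c-1/2)/\varepsilon)$ and
\[
q=\frac{\sinh(1)\,\im\Theta_\varepsilon}{\pi\rho}.
\]
This function is supported in $J_\varepsilon=[1/2-\varepsilon,1/2+\varepsilon]$. If $r=r_0\varepsilon$ with $r_0\in(0,1)$ small and fixed, then $\|q\|_{d,r}\lesssim1$.

Let $\mathcal B$ be the set of real functions $w$ with $\|w-1\|_{d,r}\le1/10$. For $w\in\mathcal B$, define $\varphi$ by \eqref{series} with $k=1$, and set $\Pi(w)=\varphi(0,\cdot)\varphi(1,\cdot)$. For small $\varepsilon$ we have $Z\le1.21$ in \eqref{phigev}, so $\|\varphi(\sigma,\cdot)-1\|_{d,r}\le1/3$. The series also shows that $\varphi(\sigma,\cdot)$ is a Lipschitz function of $w\in\mathcal B$. Hence $\Pi(w)$ and $1/\Pi(w)$ are bounded and Lipschitz on $\mathcal B$, uniformly in $\varepsilon$.

Let $\mathcal Ih$ be the primitive of $h$ with zero mean on $(0,1)$. If $h$ is supported in $J_\varepsilon$, then $\|\mathcal Ih\|_{d,r}\le(2\varepsilon+r)\|h\|_{d,r}$. Therefore
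\[
w\mapsto1-\mathcal I\big[q/\Pi(w)\big]
\]
is a contraction of $\mathcal B$ for small $\varepsilon$. Its fixed point satisfies $\|w-1\|_{d,r}\lesssim\varepsilon$ and $\int_0^1w=1$. Let $b$ be the inverse of the function $v\mapsto\int_0^vw$. By \eqref{ImD},
\[
\im D_1=-\pi\rho\,w'\,\Pi(w)=\sinh(1)\,\im\Theta_\varepsilon .
\]
The Cauchy representation in Lemma \ref{lemDs} now gives \eqref{presc}.

{\bf Step 2: the modes $k\geq2$.} Let $G_k=\tanh(k/2)/(2k)$. This is the value at $(1/2,1/2)$ of the Dirichlet Green's function of $k^2-\partial_v^2$, so
\[
|u(1/2)|^2\le G_2\big(\|u'\|^2+4\|u\|^2\big)\qquad\text{for }u\in H^1_0 .
\]
We have $B'=q/(w^2\Pi(w))$, $\rho\,\Pi(1)=\sinh(v)\sinh(1-v)$ and $\|\Pi(w)-\Pi(1)\|_{d,r}\lesssim\varepsilon$. Hence
\[
B'=\frac{\im\Theta_\varepsilon}{\pi G_1}\,(1+e),\qquad|e|\lesssim\varepsilon\ \text{ and }\ |e'|\lesssim1\ \text{ on }J_\varepsilon .
\]
Let $u\in H^1_0$. On $J_\varepsilon$ we have $(1+e)|u|^2-|u(1/2)|^2=O(\varepsilon^{1/2}\|u'\|^2)$, and the derivative of this function is $O(\|u'\|^2)$ in $L^2(J_\varepsilon)$. Also $\|(\im\Theta_\varepsilon)'\|\lesssim\varepsilon^{-1/2}$. Therefore
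\[
B'|u|^2=\frac{|u(1/2)|^2}{\pi G_1}\im\Theta_\varepsilon+h,\qquad h\in H^1_0(J_\varepsilon),\quad\|h'\|\lesssim\|u'\|^2 .
\]
By scaling, $|\Cau h|\lesssim\varepsilon^{1/2}\|h'\|$ on the closed half plane. Thus, uniformly for $\im c\geq0$,
\[
\int_0^1\frac{B'|u|^2}{v-c}\,dv=\frac{\Theta_\varepsilon(c)-1}{G_1}\,|u(1/2)|^2+O(\varepsilon^{1/2})\|u'\|^2 .
\]
If $\re\Theta\geq-1/10$ and $k\geq2$, we conclude that
\[
\re\int_0^1\overline u\,\Ray_cu\,dv\geq\Big(1-\frac{11}{10}\frac{G_2}{G_1}-C\varepsilon^{1/2}\Big)\big(\|u'\|^2+4\|u\|^2\big).
\]
Since $G_2/G_1<0.83$, $\Ray_c$ is injective for small $\varepsilon$. So $D_k$ has no zeros.
\end{proof}

The functions that we shall prescribe are supplied by the following lemma, proved in the appendix. Set
\[
E^{\rm a}(z)=1,\qquad E^{\rm b}(z)=\prod_{n\geq1}\big(1+4^{-n}z^{-2}\big),\qquad E^{\rm c}(z)=\prod_{n\geq1}\big(1-2^{-n}z^{-1}\big).
\]

\begin{lemma}\label{models}
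(1) For $d>1$ there is $\Theta_1\in\mathcal T_d$ with $\re\Theta_1\geq0$, whose only zero is a simple zero at $z=0$.

(2) For $d>2$ there is $\Theta_2\in\mathcal T_d$ which vanishes only at $z=0$ and satisfies $|\Theta_2(i\eta)|\lesssim e^{-1/\eta}$ for $\eta>0$. Moreover $E^{\rm b}\Theta_2$ and $E^{\rm c}\Theta_2$, extended by $0$ at the origin, belong to $\mathcal T_d$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm3}}
(1) For $k\geq k_0$, Lemma \ref{mode} gives $\|\omega_k(t)\|_{L^\infty}\lesssim k^{-3/2}\|\omega_0^k\|_{H^2_k}$, and this is summable. Let $k<k_0$. The function $\log(\sup|D|/|D|)$ is nonnegative and harmonic for $\im c>0$. By Harnack's inequality it is at most $C/\im c$ on bounded sets. So \eqref{green} gives $|\Phi(v,c)|\lesssim e^{C/|\im c|}\|\Omega_0\|_{H^1}$ for bounded non-real $c$. Near the lines $\re c=-1$ and $\re c=2$, $D$ is bounded below. For $\tau\geq1$ we take the contour in \eqref{contour} to be the boundary of the rectangle $-1\le\re c\le2$, $|\im c|\le\tau^{-1/2}$. This gives $|\psi|\lesssim e^{C\sqrt\tau}\|\Omega_0\|_{H^1}$. The bound on $\Omega$ follows by integrating \eqref{eqv}.

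(2) and (3). Let $\Theta_*$ be $E^{\rm a}\Theta_2$, $E^{\rm b}\Theta_2$ or $E^{\rm c}\Theta_2$ in the three cases of (2), and let $\Theta_*=\Theta_1^{m-1}$ for (3). Put
\[
\Theta(z)=\Theta_1(z)\,\Theta_*(z/\delta).
\]
Since $\Theta_1(0)=0$, and $\Theta_*$ is bounded and tends to $1$ at infinity, we have $\Theta\to\Theta_1$ uniformly as $\delta\to0$. Fix $\delta$ so that $\re\Theta\geq-1/10$, and apply Lemma \ref{inv}. Then $L_k$ has no eigenvalues for $k\geq2$. The eigenvalues of $L_1$ with $\im c\geq0$ are the point $1/2$, together with the points $1/2+i\varepsilon\delta2^{-n}$ in case (b) and the points $1/2+\varepsilon\delta2^{-n}$ in case (c). In (3), the zero at $1/2$ has order $m$. This proves everything except \eqref{growth}.

In case (a), let $k=1$ and $c_*=1/2$. Take $\Omega_0\in C_c^\infty(1/2,1)$ nonnegative and not identically zero. At $c=c_*$, both $Y_0$ and $Y_1$ are nonzero multiples of $g(\cdot,c_*)$, which is positive on $(0,1)$. By \eqref{green}, as $\eta\downarrow0$, $(D\Phi)(\cdot,c_*+i\eta)$ converges uniformly to a nonzero multiple of $g(\cdot,c_*)$. Therefore
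\[
\|\Phi(\cdot,c_*+i\eta)\|\gtrsim e^{\varepsilon\delta/\eta}\qquad\text{for small }\eta>0 .
\]
On the other hand, $\Phi(\cdot,c)=-i\int_0^\infty e^{ic\tau}\psi(\tau)\,d\tau$ for $\im c>0$. Suppose that $\|\psi(\tau)\|\lesssim e^{\beta\sqrt\tau}$ for some $\beta>0$. Since $\beta\sqrt\tau\le\eta\tau/2+\beta^2/(2\eta)$, we get
\[
\|\Phi(\cdot,c_*+i\eta)\|\lesssim\eta^{-1}e^{\beta^2/(2\eta)} .
\]
This forces $\beta^2\geq2\varepsilon\delta$, which proves \eqref{growth}. \qed

\appendix
\section{Proofs of two auxiliary lemmas}

\subsection{Proof of Lemma \ref{osc}}
Let $h=\alpha\K$ and $H=\Gamma h=\alpha'\K+\alpha\Gamma\K$. Off the diagonal,
\begin{gather*}
\partial_vh=\alpha\,\partial_v\K,\qquad\partial_vH=\alpha'\partial_v\K+\alpha\,\partial_v\Gamma\K,\\
\Gamma H=\alpha''\K+2\alpha'\Gamma\K+\alpha\Gamma^2\K .
\end{gather*}
We use \eqref{adm}, \eqref{Wemb} and $\partial_c=\Gamma-\partial_v$. In the terms with a logarithm, we place the logarithm in $L^2_c$, and $\alpha$ or $\kappa\alpha'$ in $L^\infty$. Uniformly in $v$, this gives
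\begin{equation}\label{hb}
k^2\|h\|_{L^2_c}+k\|\partial_vh\|_{L^2_c}+k\|\partial_ch\|_{L^2_c}+\|\partial_vH\|_{L^2_c}+\|\partial_cH\|_{L^2_c}\lesssim k^{-1}.
\end{equation}
Both $h$ and $H$ are continuous across the diagonal, so these are also their distributional derivatives. For $0<v<1$ we have $h(v,\sigma)=0$. Since $\kappa\alpha'$ vanishes at the endpoints, we also have $H(v,\sigma)=\alpha(\sigma)\Gamma\K(v,\sigma)$.

Integration by parts in $c$ gives $Xu=\int_0^1e^{-ic\tau}H\,dc$. A second integration by parts gives the formula for $i\tau Xu$, with $u_1=\int_0^1e^{-ic\tau}\partial_cH\,dc$. So $u$, $\partial_vu$, $i\tau u$, $\partial_vXu$ and $u_1$ are the Fourier transforms of the five functions in \eqref{hb}. The bounds follow from Plancherel's theorem and the Cauchy--Schwarz inequality.

For almost every $c$, each of these five functions is continuous in $v\in[0,1]\setminus\{c\}$. By \eqref{hb} and Vitali's theorem, each is continuous from $v\in[0,1]$ to $L^1_c$, and so has compact range in $L^1_c$. The Riemann--Lebesgue lemma holds uniformly on compact subsets of $L^1$, which gives the last claim. \qed

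\subsection{Proof of Lemma \ref{models}}
Fix $\zeta\in\Gev^d$ supported in $[-1,1]$, with $0\le\zeta\le1$ and $\zeta=1$ near $0$. With principal branches, let
\[
U_1=\log\frac{z}{z+i},\qquad U_2=-\frac iz-(-iz)^{-2/d},\qquad\Theta_j=\exp\big(U_j-\Cau[(1-\zeta)\im U_j]\big).
\]
The function $(1-\zeta)\im U_j$ is locally in $\Gev^d$ on $\R$, and it belongs to $W^{1,p}(\R)$ for large finite $p$. Its Cauchy integral is therefore continuous on the closed half plane, tends to zero at infinity, and is locally in $\Gev^d$ on $\R$. On $\R\setminus\{0\}$ we have $\im\log\Theta_j=\zeta\im U_j$, so $\Theta_j$ is real for $|x|\geq1$. Also $\Theta_j\to1$ at infinity, and $\Theta_j$ has no zeros for $z\ne0$.

Since $e^{U_1}=z/(z+i)$, we have $\Theta_1\in\mathcal T_d$, with a simple zero at the origin. The function $\im\log\Theta_1$ is bounded and harmonic, and its boundary values satisfy $|\zeta\im U_1|\le\pi/2$. Hence $\re\Theta_1\geq0$. This proves (1).

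Now let $d>2$, and put $\beta=2/d<1$. Let $E$ be one of $E^{\rm a},E^{\rm b},E^{\rm c}$. It is holomorphic for $z\neq0$, real on the real axis, tends to $1$ at infinity, and satisfies $\log|E(z)|\le C\log^2(2+1/|z|)$. For $\im z\geq0$,
\[
\re U_2\le-\frac{\im z}{|z|^2}-\cos\Big(\frac{\pi\beta}2\Big)|z|^{-\beta}.
\]
This gives the bound on $\Theta_2(i\eta)$, and shows that $E\Theta_2\to0$ as $z\to0$.

It remains to check the Gevrey regularity at the origin. Let $0<|x|\le1$, and consider the disc $|z-x|\le\delta|x|^{2-\beta}$. There $\re(-i/z)\le C\delta|x|^{-\beta}$. If $\delta$ is small, then also $\re(-iz)^{-\beta}\geq2\delta_1|x|^{-\beta}$ on the disc, with $\delta_1>0$ depending only on $\beta$. Decreasing $\delta$ if necessary, we get $|Ee^{U_2}|\le Ce^{-\delta_1|x|^{-\beta}}$ on the disc. By Cauchy's estimates,
\[
\big|\partial_x^n(Ee^{U_2})(x)\big|\le C\,n!\,\delta^{-n}|x|^{-(2-\beta)n}e^{-\delta_1|x|^{-\beta}}\le C_1^{\,n+1}(n!)^{1+(2-\beta)/\beta}=C_1^{\,n+1}(n!)^d .
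\]
All these derivatives tend to zero as $x\to0$. So $Ee^{U_2}$ is in $\Gev^d$ near the origin, and $E\Theta_2\in\mathcal T_d$. \qed

\end{document}
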